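# Asymptotic dimension, cohomological dimension, and the limits of decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group of type FP∞, or of finite virtual cohomological dimension, has finite decomposition complexity only if it has finite asymptotic dimension. Its asymptotic dimension is then at most its cohomological dimension, suitably defined, plus one. For mapping class groups and Coxeter groups the two dimensions are equal. We also prove that an infinite finitely generated group which coarsely contains its own square does not have straight finite decomposition complexity. So the Grigorchuk group is an amenable group without finite decomposition complexity, and amenable groupoids need not have finite dynamical complexity.

## 1. Introduction

Guentner, Tessera and Yu [GTY1] introduced finite decomposition complexity (FDC) as a transfinite extension of finite asymptotic dimension. They proved the stable Borel conjecture for closed aspherical manifolds whose fundamental group has FDC. Guentner–Willett–Yu [GWY] and Oyono-Oyono [O] carried the method over to groupoids, where it gives Mayer–Vietoris proofs of cases of the Baum–Connes conjecture. This paper concerns the reach of that method.

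### Previous results

For countable groups it is known [GTY2, DZ] that

finite asymptotic dimension ⇒ FDC ⇒ straight FDC ⇒ property A.

Asymptotic property C also implies straight FDC [DZ]. Linear groups and elementary amenable groups have FDC [GTY1, GTY2].

Guentner, Tessera and Yu asked whether every amenable group, and in particular the Grigorchuk group, has FDC. Smith [Sm] had shown that this group has infinite asymptotic dimension. Dranishnikov and Zarichnyi [DZ] asked whether property A implies straight FDC. The analogous problem for amenable groupoids is raised in [GWY]. To my knowledge, all groups previously known to fail FDC also fail property A.

A second problem is to compare asymptotic and cohomological dimension. Gersten showed that cd G ≤ asdim G for groups of type FP. The right side can be infinite, even for closed aspherical manifolds [Sa]. Dranishnikov [Dr] proposed that equality should hold when it is finite. I know of no previous general upper bound for a finite asymptotic dimension in terms of cd G. For mapping class groups the asymptotic dimension is finite [BBF], is at most quadratic in the complexity of the surface [BHS], and was computed in genus at most 2 [BF].

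### New results

Put ν(G) = sup{k : Hᵏ(G; ℤG) ≠ 0}. If G is of type FP∞ and vcd G < ∞, then ν(G) = vcd G [Br, Ch. VIII].

**Theorem A.** *Let G be an infinite countable group with FDC, for example a group of finite asymptotic dimension.*

1. *If vcd G < ∞, then asdim G ≤ vcd G + 1.*
2. *If G is of type FP∞, then ν(G) is finite and ν(G) ≤ asdim G ≤ ν(G) + 1.*
3. *We have asdim G = ν(G) if G is a Poincaré duality group, or if G acts isometrically, metrically properly and coboundedly on a space with a conical geodesic bicombing, such as a CAT(0) or injective space.*

**Corollary A.**

1. *The mapping class group of an orientable surface of finite type satisfies asdim = vcd. For a closed surface of genus g ≥ 2, its asymptotic dimension is 4g − 5.*
2. *Every finitely generated Coxeter group satisfies asdim = vcd.*
3. *The fundamental group of a closed aspherical n-manifold has FDC if and only if its asymptotic dimension is n.*

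Thus the FDC hypothesis in the stable Borel theorem of [GTY1] is equivalent to finite asymptotic dimension.

**Theorem B.** *Let X₀, X₁, … be infinite, connected, locally finite graphs. Suppose that $X_{j+1}\times X_{j+1}$ coarsely embeds in $X_j$ for every j. Then X₀ does not have straight FDC. Hence it has neither FDC nor asymptotic property C.*

**Corollary B.**

1. *Straight FDC fails for every infinite finitely generated group G in which G × G coarsely embeds, such as Thompson's group F. It fails for every finitely generated branch group, such as the Grigorchuk group.*
2. *There is a finitely presented amenable group without straight FDC. In particular, property A does not imply straight FDC.*
3. *There is a free minimal action on the Cantor set whose groupoid is amenable but does not have finite dynamical complexity.*

I do not decide whether the value ν(G) + 1 occurs in Theorem A(2).

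**Methods and credit.** Dranishnikov [Dr] showed that lowering asymptotic dimension amounts to finding bounded integral primitives of obstruction cocycles. Section 4 adapts his argument. The new input, in Section 3, is a construction of primitives whose bound does not depend on the scale. Rounding real primitives is a familiar device in quantitative topology [CDMW], and our controlled chain maps are close to those of Margolis [M]. Yamauchi [Y] proved a dimension gap for graphs of large girth. Theorem A(2) is a coarse analogue of Kropholler's theorem on groups of type FP∞ [K]. Its proof and that of Theorem B share a nerve construction, given in Section 5.

## 2. Definitions

Countable groups carry proper left-invariant metrics. Graphs carry the path metric on their vertices, and products carry the sum metric. A set is *r-small* if its diameter is at most r. A collection of sets is *r-disjoint* if distinct members are more than r apart. It is *bounded* if its members have uniformly bounded diameter.

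Let 𝒴 and 𝒵 be families of subsets of a metric space X. We say 𝒴 is *(m,r)-decomposable over 𝒵* if every Y ∈ 𝒴 is the union of m+1 r-disjoint collections of members of 𝒵.

* We write **asdim 𝒴 ≤ m** if, for every r, 𝒴 is (m,r)-decomposable over a bounded family. Equivalently, for every R there is D such that each Y ∈ 𝒴 has a partition into D-small sets, at most m+1 of which meet any R-small subset of Y. The usual proof of this equivalence [BD] is uniform in Y.
* The **FDC** families form the smallest class that contains the bounded families and has this property: if for every r the family 𝒴 is (1,r)-decomposable over some member of the class, then 𝒴 is in the class. The space X has FDC if {X} does.
* X has **straight FDC** if for all R₁ ≤ R₂ ≤ … there are families {X} = 𝒴₀, …, $\mathcal Y_\ell$ such that $\mathcal Y_{t-1}$ is $(1,R_t)$-decomposable over $\mathcal Y_t$ and $\mathcal Y_\ell$ is bounded.

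These properties pass to subspaces and are coarse invariants.

## 3. Fillings and rounding

Let Δ(X) be the simplicial complex of all nonempty finite subsets of X. Orient its simplices by a total order on X, and let $C_*$ be its integral chain complex, with the ℓ¹-norm. We regard cochains as homomorphisms, so δu = u∂. The integer part ⌊u⌋ and the fractional part {u} of a real cochain are taken simplex by simplex.

A homomorphism $T:C_k\to C_l$ is **controlled** if for every r there is r′ such that, for every r-small simplex σ, the chain Tσ has norm at most r′ and all its vertices lie within r′ of σ. Sums and composites of controlled maps are controlled.

If $\Phi:C_*\to C_*$ is a controlled chain map preserving the augmentation, then

$$1-\Phi=\partial H+H\partial\quad\text{with }H\text{ controlled}.\tag{1}$$

Indeed, define Hσ inductively as the cone, from a vertex of σ, on the reduced cycle σ − Φσ − H∂σ.

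For n ≥ 1, an **n-filling** is a controlled map $h:C_n\to C_{n+1}$ with ∂hz = z for every n-cycle z.

**Lemma 3.1.** *A space with an n-filling has an (n+1)-filling. A countable group with cd G ≤ n has an equivariant n-filling.*

*Proof.* Given an n-filling h, send an (n+1)-simplex σ to the cone, from a vertex of σ, on the cycle σ − h∂σ. This is an (n+1)-filling.

If cd G ≤ n, then G is torsion-free, so $C_*$ is a free ℤG-resolution of ℤ. The module $C_n/\partial C_{n+1}$ is projective. Hence there is an equivariant retraction of $C_n$ onto $\partial C_{n+1}$. Lift it to an equivariant map $h:C_n\to C_{n+1}$. This map is controlled, because there are finitely many orbits of r-small n-simplices. ∎

**Definition 3.2.** The space X has **property (Rₙ)** if for every ρ there is r ≥ ρ with the following property. Let A ⊂ X. Let α be a real n-cochain such that δα is integral and |α(τ)| ≤ 1/r for all r-small τ disjoint from A. Then there is an integral n-cochain b with δb = δα such that every ρ-small n-simplex τ satisfies

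$$|\alpha(\tau)-b(\tau)|\le n+3,\qquad\text{and}\qquad b(\tau)=0\ \text{ if } d(\tau,A)>r.$$

What matters is that the bound n+3 does not depend on ρ.

A **descent** on X consists of a 1-Lipschitz function β: X → ℝ, maps ψⱼ: X → X for integers j ≥ 0, and a constant C, such that

$$d(\psi_jx,\psi_jy)\le Cd(x,y)+C,\qquad d(\psi_jx,x)\le j+C,\qquad |\beta(\psi_jx)-\beta(x)+j|\le C.$$

**Proposition 3.3.** *Property (Rₙ) holds in each of these cases:*

* (a) *n ≥ 2 and X has an (n−1)-filling;*
* (b) *X has an n-filling and a descent;*
* (c) *X is a Poincaré duality group of dimension n ≥ 1.*

*Proof.* Let h be the filling, taken to be equivariant in case (c). Define $p:C_n\to C_n$ by p = h∂ in case (a), and by p = 1 − ∂h otherwise. In every case p is controlled, ∂p = ∂ and p∂ = 0.

Fix ρ. Choose ρ′ so that pτ consists of ρ′-small simplices whenever τ is ρ-small. Let γ equal α on the ρ′-small simplices that meet A, and let it be zero elsewhere.

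Call a cochain constructed from γ *local* if, for each s, it vanishes on all s-small simplices far enough from A, where the required distance does not depend on A or γ. We will show that

$$\gamma p=m+t+\delta\theta,\tag{2}$$

where m is a local integral cocycle, θ is a local real cochain, and |t| ≤ 1 on ρ-small simplices.

Assume (2), and put

$$b=\alpha(1-p)+m+\delta\lfloor\theta\rfloor.$$

Each (1−p)τ is an integral cycle, and hence an integral boundary. Since δα is integral, so is b. Since p∂ = 0, we have δb = δα. Moreover,

$$\alpha-b=(\alpha-\gamma)p+t+\delta\{\theta\}.$$

Let τ be ρ-small, and take r large. Then |(α−γ)(pτ)| ≤ ‖pτ‖/r ≤ 1. Therefore |α(τ) − b(τ)| ≤ 1 + 1 + (n+1).

If also d(τ,A) > r, then m(τ) = δ⌊θ⌋(τ) = 0 by locality. The integer α((1−p)τ) has absolute value at most ‖(1−p)τ‖/r < 1. So b(τ) = 0.

It remains to prove (2).

*Case (a).* Take m = t = 0 and θ = γh.

*Case (b).* We push γp onto widely spaced level sets of β, reduce it modulo 1, and spread it out again.

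Each ψⱼ induces a controlled chain map. Let Hⱼ be its homotopy from (1). Every cocycle u satisfies u − uψⱼ = δ(uHⱼ).

Write β(τ) for the value of β at the first vertex of τ. For each s there is M(s), *independent of j*, with the following property. If τ is s-small, then ‖pψⱼτ‖ ≤ M(s), and every simplex τ′ of pψⱼτ is M(s)-small and satisfies

$$|\beta(\tau')-\beta(\tau)+j|\le M(s).\tag{3}$$

Put M₁ = M(ρ) and M₂ = M₁ + M(M₁) + 1. Fix an integer k ≥ M₁(2M₂+1). For 0 ≤ i < k, let γᵢ be the restriction of γ to the simplices with ⌊β⌋ ≡ −i mod k. Define cocycles

$$u=\sum_{i=0}^{k-1}\gamma_ip\psi_i,\qquad m=\lfloor u\rfloor p,\qquad v=\{u\}p,\qquad t=\frac1k\sum_{j=0}^{k-1}v\psi_j.$$

As u vanishes on boundaries, u = up = m + v. So (2) holds with

$$\theta=\sum_i\gamma_ipH_i+\frac1k\sum_jvH_j.$$

Locality is preserved by linear combinations, integer and fractional parts, and composition with fixed controlled maps. Hence m and θ are local.

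By (3), if τ′ is s-small and u(τ′) ≠ 0, then β(τ′) lies within M(s)+1 of kℤ. Now let τ be ρ-small. Then |v(ψⱼτ)| ≤ M₁. By (3) again, v(ψⱼτ) = 0 unless β(τ) − j lies within M₂ of kℤ. This happens for at most 2M₂+1 of the k values of j. So |t(τ)| ≤ 1.

*Case (c).* Write X = G. The complex $\operatorname{Hom}_G(C_*,\mathbb ZG)$ consists of the integral cochains that are finitely supported on each orbit of simplices. Call such cochains *finite*. For each s, a finite cochain is nonzero on only finitely many s-small simplices.

Let ζ be a finite cocycle generating Hⁿ(G; ℤG) ≅ ℤ. For x ∈ G let $\zeta_x=\pm x\zeta$, with the sign that makes it cohomologous to ζ.

For a ρ′-small n-simplex σ, let x(σ) be its first vertex and $1_\sigma$ its indicator cochain. As p is equivariant, $1_\sigma p$ is a finite cocycle. So there are integers $k_\sigma$ and finite cochains $\theta_\sigma,\theta_{xy}$ with

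$$1_\sigma p=k_\sigma\zeta_{x(\sigma)}+\delta\theta_\sigma,\qquad \zeta_x-\zeta_y=\delta\theta_{xy}.$$

Let k be the sum of |ζ(τ)| over all ρ-small τ. Since G is infinite and finitely generated, it has a bounded partition into sets U with |U| ≥ k. For example, take the Voronoi cells of a maximal (2k+1)-separated set in a word metric.

Up to translation there are finitely many pairs (σ, x(σ)), and finitely many pairs (x,y) lying in a common U. We may therefore take the corresponding $\theta_\sigma$ and $\theta_{xy}$ to be translates, by x(σ) and x respectively, of members of a fixed finite list of finite cochains.

Choose $x_U\in U$ and put

$$a_U=\sum_{x(\sigma)\in U}k_\sigma\gamma(\sigma),\qquad m=\sum_U\lfloor a_U\rfloor\zeta_{x_U},\qquad t=\sum_U\frac{\{a_U\}}{|U|}\sum_{x\in U}\zeta_x.$$

These sums are finite on each simplex. Then γp − m − t = δθ, where θ is a combination of the $\theta_\sigma$ and $\theta_{xy}$. Only sets U within distance ρ′ of A contribute, so m and θ are local. For ρ-small τ we have $\sum_x|\zeta_x(\tau)|\le k$, and hence |t(τ)| ≤ 1. ∎

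A *conical geodesic bicombing* on a metric space W is a choice of constant-speed geodesics $\sigma_{xy}:[0,1]\to W$ from x to y such that

$$d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').$$

**Lemma 3.4.** *Let an infinite group G act isometrically, metrically properly and coboundedly on such a space W. Then G has a descent for some proper left-invariant metric.*

*Proof.* For o ∈ W write |x| = d(o,x). Put $t_x=\max(0,1-j/|x|)$, with $t_o=0$, and $\pi_j(x)=\sigma_{ox}(t_x)$. If |y| ≤ |x|, then

$$d(\pi_jx,\pi_jy)\le d(x,y)+(t_x-t_y)|y|\le d(x,y)+t_x|x|-t_y|y|\le2d(x,y).$$

Fix e ∈ W. Give G the metric d(g,g′) = d(ge,g′e) + 1 for g ≠ g′. Choose $\psi_j^o(g)\in G$ whose orbit point is within a fixed distance of πⱼ(ge). Put $\beta^o(g)=d(o,ge)-d(o,e)$.

These maps satisfy the first two descent inequalities with a constant independent of o. They satisfy the third whenever d(o,ge) ≥ j. For fixed g and j, the element $\psi_j^o(g)$ ranges over a finite set and $\beta^o(g)$ is bounded. Let o tend to infinity and pass to a pointwise convergent subsequence. ∎

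## 4. Lowering asymptotic dimension

Give geometric simplices the ℓ¹-metric. Let ω be the rotation-invariant volume form on Sⁿ of total mass 1, where n ≥ 1. We use two standard facts; compare [Dr, §3].

**(E1)** *For all k and λ there is λ′ such that every null-homotopic map ∂Δᵏ → Sⁿ that is λ-Lipschitz on each face has a λ′-Lipschitz extension to Δᵏ.*

By Arzelà–Ascoli, every such map is within uniform distance 1 of one of finitely many of them. Fix Lipschitz extensions of those, and use normalized linear interpolation in a collar.

**(E2)** *For all λ and e ∈ ℤ there is λ′ such that every λ-Lipschitz g: Δⁿ → Sⁿ can be replaced by a λ′-Lipschitz map with the same boundary values and with $\int g^*\omega$ changed by e.*

Precompose g with a fixed Lipschitz map that collapses a central ball radially and fixes the boundary. On that ball insert a rotated copy of a fixed Lipschitz map of degree e.

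Let $L_\rho\subset\Delta(X)$ consist of the ρ-small simplices of dimension at most n+1. For f: X → ℝⁿ⁺¹, let $\bar f$ be its affine extension to Δ(X).

**Lemma 4.1.** *There is Λ = Λ(n) with the following property. Suppose X has (Rₙ), and fix ρ. If ε is small enough, then for every ε-Lipschitz f: X → ℝⁿ⁺¹ there is a map $g:L_\rho\to S^n$ such that:*

* *g is Λ-Lipschitz on each simplex;*
* *$g=\bar f/|\bar f|$ on each simplex contained in a ball B(y,ρ) with |f(y)| ≥ 1.*

*Proof.* Take r from (Rₙ), and let A = {x : |f(x)| < 1/2}. Assume εr ≤ 1/4.

On each r-small simplex disjoint from A we have $|\bar f|\ge1/4$. So $g_0=\bar f/|\bar f|$ is defined there and is 4εr-Lipschitz. Using (E1), extend g₀ inductively over the rest of the n-skeleton of Δ(X). Its Lipschitz constant on each simplex is bounded in terms of n alone.

Put $\alpha(\tau)=\int_\tau g_0^*\omega$. This cochain is bounded in terms of n. Its coboundary is integral, since δα(σ) is the degree of g₀ on ∂σ. On r-small simplices disjoint from A we have |α| ≤ cₙ(εr)ⁿ, which is at most 1/r for small ε.

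Let b be given by (Rₙ). On $L_\rho$ it is bounded in terms of n alone. On each n-simplex τ of $L_\rho$ with b(τ) ≠ 0, use (E2) to change the integral by −b(τ). The degree on the boundary of every (n+1)-simplex of $L_\rho$ is now δα − δb = 0.

Simplices farther than r from A have not been altered, and we keep g₀ on them. Extend over the other (n+1)-simplices by (E1). All Lipschitz constants depend only on n.

Finally, if |f(y)| ≥ 1, then d(y,A) ≥ 1/(2ε). This exceeds r + ρ for small ε, which gives the second assertion. ∎

**Proposition 4.2.** *If X has (Rₙ), then every family 𝒴 of subsets of X with asdim 𝒴 ≤ n+1 has asdim 𝒴 ≤ n.*

*Proof.* Fix R and Y ∈ 𝒴. All constants below are independent of Y. We use the hypothesis at two scales.

*First scale.* Choose s ≥ R so large that η = 2Λ(n+2)R/s satisfies $2\eta\sqrt{n+2}<1$. Write Y as the union of 3s-disjoint collections $\mathcal U_0,\dots,\mathcal U_{n+1}$ of D-small sets, and mark a point in each set.

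For y ∈ Y, give the marked point of each U the weight max(0, 1 − d(y,U)/s). The total weight is at least 1. Normalize to get a probability measure $\mu_y$, viewed as a point of Δ(X).

Put ρ = 2D + 3s. Then $\mu_y$ is supported in B(y,ρ). If d(x,y) ≤ R, then $\mu_x$ and $\mu_y$ together use at most one member of each 𝒰ᵢ. So they lie in a common simplex of $L_\rho$, and

$$\|\mu_x-\mu_y\|_1\le2(n+2)R/s.$$

*Second scale.* Choose S ≥ R so large that $\varepsilon=2\sqrt{n+2}/S$ is small enough for Lemma 4.1 and ερ < 1. Write Y as the union of 3S-disjoint bounded collections $\mathcal V_0,\dots,\mathcal V_{n+1}$. For x ∈ X put

$$w_i(x)=\max\Big(0,\ 1-d\big(x,\textstyle\bigcup\mathcal V_i\big)/S\Big).$$

Let f(x) be the orthogonal projection of (2wᵢ(x))ᵢ onto the sum-zero hyperplane of ℝⁿ⁺², which we identify with ℝⁿ⁺¹. Then f is ε-Lipschitz. Take g from Lemma 4.1 and put $\xi(y)=g(\mu_y)$. This is a unit vector with coordinate sum zero, and |ξ(x) − ξ(y)| ≤ η whenever d(x,y) ≤ R.

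*Recolouring.* Colour y ∈ Y by an index i that maximizes ξᵢ(y). We claim that wᵢ(y) > 0.

Suppose instead that wᵢ(y) = 0, and choose l with $w_l(y)=1$. Then $f_l(y)-f_i(y)=2$, so |f(y)| ≥ 1. Hence ξ(y) is a positive multiple of $\bar f(\mu_y)$, which lies within ερ < 1 of f(y). This forces $\xi_l(y)>\xi_i(y)$, a contradiction.

We can therefore assign y to the unique member of 𝒱ᵢ at distance less than S from y. This gives a uniformly bounded partition of Y. An R-small subset meets at most one class of each colour.

Suppose an R-small subset contained all n+2 colours. At any of its points y, any two coordinates of ξ(y) would then differ by at most 2η. As they sum to zero, $|\xi(y)|\le2\eta\sqrt{n+2}<1$, which is false. So every R-small subset meets at most n+1 classes. ∎

**Theorem 4.3.** *If X has an n-filling, then every FDC family of subsets of X has asymptotic dimension at most n+1. If X also has (Rₙ), the bound is n.*

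*Proof.* By Lemma 3.1 and Proposition 3.3(a), X has $(R_N)$ for all N ≥ n+1. By Proposition 4.2, every family of finite asymptotic dimension therefore has asymptotic dimension at most n+1.

Suppose that for each r the family 𝒴 is (1,r)-decomposable over a family of asymptotic dimension at most n+1. Decomposing the pieces once more at scale r shows that asdim 𝒴 ≤ 2n+3. Hence asdim 𝒴 ≤ n+1.

So the families of asymptotic dimension at most n+1 form a class with the closure property that defines FDC. This proves the first assertion. One more application of Proposition 4.2 proves the second. ∎

## 5. The nerve of a straight decomposition

A **tower** of depth ℓ ≥ 1 at scales $R_1\le\dots\le R_\ell$ is a sequence of partitions $\{X\}=\mathcal P_0,\dots,\mathcal P_\ell$ of X, each refining the previous one, with two properties:

* For t ≥ 1 the members of $\mathcal P_t$ are coloured 0 or 1. Distinct members with the same colour and the same parent are more than $R_t$ apart.
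* The members of $\mathcal P_\ell$, called *leaves*, form a bounded family.

If X has straight FDC, then for every nondecreasing sequence of scales it has a tower of some depth. To get one, remove overlaps from the decompositions and restrict each to the preceding pieces.

Define a simplicial complex K whose vertices are the leaves. A set of leaves spans a simplex if any two of them have ancestors of different colours at the first level where their ancestors differ. The leaves of a simplex have distinct colour sequences, so

$$\dim K<2^\ell.$$

For finite S ⊂ X, let K[S] be the full subcomplex on the leaves that meet S.

A **cell system** over X is a chain complex $E_*$ of free modules over ℤ or 𝔽₂, in nonnegative degrees, with a basis of *cells*. Each cell c has a nonempty finite set V(c) ⊂ X. We require that V(c) is a point for 0-cells, that V(c′) ⊂ V(c) when c′ occurs in ∂c, and that boundaries of 1-cells have coefficient sum zero.

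**Lemma 5.1.** *Suppose diam V(c) ≤ $R_t$ whenever dim c ≤ 2ᵗ and 1 ≤ t ≤ ℓ. Then there is a chain map $\varphi:E_*\to C_*(K)$ such that φ(c) lies in K[V(c)] for each cell c, and each 0-cell is sent to the leaf containing its point.*

*Proof.* Construct φ by induction on dimension. It suffices to show that $\widetilde H_{k-1}(K[S])=0$ when S = V(c) and k = dim c ≥ 1.

If k ≤ 2, then S is R₁-small, so K[S] is a simplex. If $k>2^\ell$, the group vanishes for dimension reasons.

Otherwise $2^t<k\le2^{t+1}$ with 1 ≤ t < ℓ, and S is $R_{t+1}$-small. For a piece Y of the tower, let $K_Y$ be the full subcomplex of K[S] on the leaves inside Y. If $Y\in\mathcal P_t$, then $K_Y$ is a simplex or is empty. For every piece Y that is not a leaf, $K_Y$ is the join

$$\Big(\bigsqcup_{Y'\text{ child of colour }0}K_{Y'}\Big)*\Big(\bigsqcup_{Y'\text{ child of colour }1}K_{Y'}\Big).$$

Joins and disjoint unions preserve homotopy equivalences. Replace the nonempty complexes at level t by points and move up t levels. This shows that K[S] is homotopy equivalent to a complex of dimension at most 2ᵗ − 1, which is less than k − 1. ∎

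**Proposition 5.2.** *Let G be an infinite group of type FP∞.*

1. *If G has straight FDC, then it has an n-filling for some n ≥ 1.*
2. *If n ≥ 1 is least such that G has an n-filling, then Hⁿ(G; ℤG) ≠ 0.*
3. *Hᵏ(G; ℤG) = 0 for k > asdim G.*

Part 3 is known; we include the short proof.

*Proof.* Let $E_*$ be a resolution of ℤ by finitely generated free ℤG-modules, with E₀ = ℤG. Its cells are the translates ge of free generators e. Let V(ge) consist of g together with the sets V(c′) for the cells c′ in ∂(ge). These sets have bounded diameter in each dimension. The finitely supported integral cochains on $E_*$ compute $H^*(G;\mathbb ZG)$.

Define controlled maps among $E_*$ and $C_*$ as before, using V(c) as the vertex set of c. In both complexes, a reduced cycle of bounded norm and diameter bounds a nearby chain of bounded norm. In $C_*$ this follows by coning. In $E_*$ there are only finitely many such cycles up to translation.

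Induction on degree now gives controlled augmentation-preserving chain maps $\iota:E_*\to C_*$ and $\kappa:C_*\to E_*$. It also shows that (1) holds for $E_*$.

(1) Choose scales as required by Lemma 5.1 and a tower of depth ℓ at these scales. Construct φ using fillings of least norm. In each dimension K[V(c)] has boundedly many vertices, so ‖φ(c)‖ is bounded, by induction.

Send each leaf to one of its points. This turns φ into a controlled chain map $\varphi':E_*\to C_*$. Put $n=2^\ell-1$. Then Φ = φ′κ vanishes in degree n+1, so it kills n-cycles, which are boundaries. The homotopy H in (1) is therefore an n-filling.

(2) Suppose Hⁿ(G; ℤG) = 0. Let h be an n-filling and p = 1 − ∂h. For an n-simplex σ, let $u_\sigma(c)$ be the coefficient of σ in pιc. Since p∂ = 0, this is a cocycle on $E_n$.

Because pι is controlled, the σ with $u_\sigma\ne0$ have bounded diameter. Also each $u_\sigma$ has uniformly bounded values and is supported within a uniform distance of σ. Thus the $u_\sigma$ fall into finitely many translation classes.

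We can therefore write $u_\sigma=\delta\theta_\sigma$, with integral cochains $\theta_\sigma$ satisfying uniform bounds of the same kind, and $\theta_\sigma=0$ when $u_\sigma=0$. The formula $\Theta c=\sum_\sigma\theta_\sigma(c)\sigma$ defines a controlled map $E_{n-1}\to C_n$ with pι = Θ∂.

Let $z\in C_{n-1}$ be a reduced cycle, and write κz = ∂w. Then

$$\partial\Theta\kappa z=\partial p\iota w=\partial\iota w=\iota\kappa z.$$

Write 1 − ικ = ∂H + H∂. The controlled map h′ = Θκ + H satisfies ∂h′z = z. For n ≥ 2 this contradicts minimality. For n = 1, take z = x − y with x and y far apart. Comparing terms near x gives ∂h′x = x. This is impossible, since boundaries have coefficient sum zero.

(3) Let k > asdim G. The simplices occurring in $\iota(E_k)$ have bounded diameter. Choose a bounded partition of G such that each of them meets at most k classes. Let λ collapse each class to one of its points. Then λι = 0 on $E_k$.

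Write 1 − κλι = ∂H + H∂ on $E_*$. Every finitely supported k-cocycle u then equals δ(uH), and uH is finitely supported. ∎

**Proof of Theorem A.** For (1), pass to a finite-index subgroup of finite cohomological dimension, and apply Lemma 3.1 and Theorem 4.3.

For (2), FDC implies straight FDC. So Proposition 5.2 gives a least n for which G has an n-filling. That proposition and Theorem 4.3 give

$$n\le\nu(G)\le\operatorname{asdim}G\le n+1.$$

For (3), Poincaré duality groups are of type FP, so the result follows from Proposition 3.3(c), Theorem 4.3 and part (2). In the bicombed case G has a bounded quasi-geodesic combing, so it is of type FP∞ [AB]. With n as above, Lemma 3.4 and Proposition 3.3(b) give (Rₙ). Hence asdim G ≤ n ≤ ν(G) ≤ asdim G. ∎

**Proof of Corollary A.** The statements are trivial for finite groups.

Mapping class groups have finite asymptotic dimension [BBF]. They act metrically properly and coboundedly on injective spaces [HHP], and these spaces have conical geodesic bicombings [L]. Their vcd is finite, and equals 4g − 5 for closed surfaces of genus g ≥ 2 [Ha].

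Finitely generated Coxeter groups have finite asymptotic dimension [DJ], and they are CAT(0) groups of finite vcd [Da].

The fundamental group of a closed aspherical n-manifold is a Poincaré duality group of dimension n.

Theorem A(3) applies in each case. The converse in (3) holds because finite asymptotic dimension implies FDC. ∎

## 6. Spaces that contain their own square

We construct cell systems that are cohomologically trivial in an arbitrarily long range of degrees, while the size of their k-cells is bounded in terms of k alone. These are chain complexes, and we do not need to realize them as spaces. Coefficients in this section are in 𝔽₂.

A **periodic complex** P is a chain complex with bases $P_k$, k ≥ 0, such that:

* (P₀, P₁, ∂) is a connected graph;
* every cell of positive dimension has nonzero boundary;
* some group ℤᵐ acts freely on the cells, commuting with ∂, with finitely many orbits in each dimension.

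Put V(v) = {v} for vertices. For other cells let V(c) be the union of the sets V(c′) over the cells c′ in ∂c. This makes P a cell system over its graph. Let $s_k(P)$ be the largest diameter of V(c) with dim c ≤ k. Thus s₁(P) = 1.

Let Aᵏ be the space of finitely supported k-cochains. By periodicity δ maps Aᵏ to Aᵏ⁺¹. Call P **q-exact** if $H^j(A^*)=0$ for all j < q. The line, with no higher cells, is 1-exact.

**Proposition 6.1.** *If P is $2^\ell$-exact, then its graph has no tower of depth ℓ at scales $R_t\ge s_{2^t}(P)$.*

*Proof.* Suppose there is such a tower, and take φ from Lemma 5.1. For a suitable D, the image of φ lies in the subcomplex K′ of K consisting of the simplices whose leaves have D-small union. The complex K′ is locally finite.

For a j-simplex σ of K′, let $u_\sigma(c)$ be the coefficient of σ in φ(c). Then $u_\sigma\in A^j$ is supported within a uniform distance of the leaves of σ. Write τ > σ when σ is a codimension-one face of τ in K′. Since φ is a chain map,

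$$\delta u_\sigma=\sum_{\tau>\sigma}u_\tau.$$

By descending induction on j we construct $h_\sigma\in A^{j-1}$, supported within a uniform distance of the leaves of σ, such that

$$u_\sigma=\delta h_\sigma+\sum_{\tau>\sigma}h_\tau.\tag{4}$$

Here A⁻¹ = 0. Given the $h_\tau$, put $z_\sigma=u_\sigma+\sum_{\tau>\sigma}h_\tau$. Then

$$\delta z_\sigma=\sum_{\tau>\sigma}(u_\tau+\delta h_\tau)=\sum_{\pi>\tau>\sigma}h_\pi=0,$$

because each π occurs twice. Since $j\le\dim K<2^\ell$, exactness gives $z_\sigma=\delta h_\sigma$. The $z_\sigma$ have supports of uniformly bounded diameter, so there are finitely many of them up to ℤᵐ. The $h_\sigma$ can therefore be chosen with the required uniform support bound.

For a leaf U, the cochain $u_U$ is the indicator function of U. So (4) reads

$$1_U=\sum_{e>U}h_e.$$

Evaluate at a vertex x and sum over all U. By the support bound only finitely many terms are nonzero. The left side sums to 1. The right side sums to 0, because every edge of K′ has two ends. This is a contradiction. ∎

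We now define the **square** $P^\square$ of a periodic complex. Its cells of dimension at most 2 are those of the Cartesian square of the graph of P, with the usual boundaries. So its 2-cells are the products of two edges.

For k ≥ 3, its k-cells are symbols c ∗ c′, where

$$c\in P_a,\qquad c'\in P_b,\qquad a,b\ge2,\qquad a+b=k+1.$$

Let ∂′ equal ∂ in dimensions at least 3, and zero in dimension 2. Extending × and ∗ bilinearly, set

$$\partial(c*c')=\begin{cases}\partial c\times\partial c'&\text{if }a=b=2,\\ \partial'c*c'+c*\partial'c'&\text{otherwise.}\end{cases}$$

We have ∂² = 0 on 3-cells because a product of two 1-cycles is a cycle. On 4-cells it follows from ∂² = 0 in P. In higher dimensions it is the usual identity for a tensor product of complexes. With the product action, $P^\square$ is a periodic complex.

Since V(c ∗ c′) ⊂ V(c) × V(c′) and a, b ≤ k − 1, we have

$$s_k(P^\square)\le2s_{k-1}(P)\qquad(k\ge2).\tag{5}$$

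The drop from k to k−1 in (5) will keep cells small when we iterate.

**Lemma 6.2.** *If P is q-exact and q ≥ 1, then $P^\square$ is (q+1)-exact.*

*Proof.* Let N = A¹/δA⁰. Let B be the complex A² → A³ → ⋯, beginning in degree 2. The finitely supported cochain complex of $P^\square$ is

$$A^0\otimes A^0\to(A^1\otimes A^0)\oplus(A^0\otimes A^1)\to A^1\otimes A^1\xrightarrow{\ \delta\otimes\delta\ }(B\otimes B)^4\to(B\otimes B)^5\to\cdots.$$

We apply the Künneth formula in each degree k ≤ q.

* *Degrees 0 and 1.* The map A⁰ → A¹ is injective. So the cohomology vanishes in these degrees, and the second arrow has cokernel N ⊗ N.
* *Degree 2.* If q ≥ 2, then N → A² is injective. Hence so is N ⊗ N → A² ⊗ A².
* *Degree 3.* If q ≥ 3, then N maps onto H²(B). Hence N ⊗ N maps onto H²(B) ⊗ H²(B), which is the space of cocycles in (B ⊗ B)⁴.
* *Degree k, with 4 ≤ k ≤ q.* The cohomology is the sum of $H^a(B)\otimes H^b(B)$ over a + b = k + 1 with a, b ≥ 2. In each summand one index lies between 3 and q − 1, where B has no cohomology. ∎

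Let $P^{(L)}$ be obtained from P by subdividing every edge into L edges. Keep the higher cells, and replace each edge by its subdivision in the boundaries of 2-cells. This is again a periodic complex, and

$$s_k(P^{(L)})\le L(s_k(P)+1)\le2Ls_k(P)\qquad(k\ge1).\tag{6}$$

Subdivision preserves q-exactness. To see this, restrict 0-cochains to the old vertices and sum 1-cochains along each old edge. This defines a surjection of cochain complexes. Its kernel consists of the functions on the new vertices, in degree 0, and the 1-cochains with sum zero along each old edge, in degree 1. The map δ is an isomorphism between these two spaces, so the kernel is acyclic.

**Proof of Theorem B.** A coarse embedding of a connected graph is Lipschitz. Let the positive integer $L_j$ be a Lipschitz constant for $X_{j+1}\times X_{j+1}\to X_j$, and put

$$R_t=\prod_{0\le j<2^t}4L_j.$$

Suppose X₀ has straight FDC. Then it has a tower of some depth ℓ at these scales. Put $q=2^\ell$.

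The graph $X_{q+1}$ contains a geodesic ray, so its Cartesian square contains an isometric line. Map this line into $X_q$ and subdivide it. This gives a 1-Lipschitz coarse embedding of the line $Q_q$ into $X_q$.

For j = q−1, …, 0, define

$$Q_j=(Q_{j+1}^\square)^{(L_j)}.$$

Suppose the graph of $Q_{j+1}$ has a 1-Lipschitz coarse embedding into $X_{j+1}$. Then the graph of $Q_{j+1}^\square$ has an $L_j$-Lipschitz coarse embedding into $X_j$. Send each subdivided edge along a shortest path, pausing if necessary. This gives a 1-Lipschitz coarse embedding of the graph of $Q_j$ into $X_j$.

Pulling back the tower on X₀, we obtain a tower of depth ℓ on the graph of Q₀ at the same scales. Its leaves form a bounded family because the map is a coarse embedding.

By Lemma 6.2, Q₀ is (q+1)-exact. By (5) and (6), $s_k(Q_j)\le4L_j\,s_{k-1}(Q_{j+1})$ for k ≥ 2. Iterating until we reach s₁ = 1 gives $s_{2^t}(Q_0)\le R_t$ for t ≤ ℓ. This contradicts Proposition 6.1. ∎

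**Proof of Corollary B(1) and (2).** If G × G coarsely embeds in G, take every $X_j$ to be a Cayley graph of G. Thompson's group F contains F × F.

In a finitely generated branch group, the rigid stabilizers of the vertices of any one level are conjugate, and their direct product has finite index. Each is therefore infinite and finitely generated. Each contains the product of the rigid stabilizers of two children. Take $X_j$ to be a Cayley graph of a rigid stabilizer at level j.

The Grigorchuk group is a branch group [dlH, Ch. VIII]. It embeds in a finitely presented amenable group [Gr]. Straight FDC passes to subgroups, and amenable groups have property A. ∎

## 7. Groupoids

Let a countable group Γ act on a nonempty compact Hausdorff space Z, and fix a proper length function on Γ.

Suppose an open subgroupoid ℋ of Γ ⋉ Z decomposes over a set of open subgroupoids, in the sense of [GWY] or of [O]. Then for every r there are an open cover V₁ ∪ V₂ of its unit space and members ℋ₁, ℋ₂ of that set with the following property: ℋᵢ contains every arrow (g,z) ∈ ℋ with z ∈ Vᵢ and |g| ≤ r. This is all we use.

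The groupoid Γ ⋉ Z has *finite decomposition complexity with respect to 𝒟* if it lies in the smallest set that contains 𝒟 and is closed under decomposition. *Finite dynamical complexity* is the case where 𝒟 consists of the relatively compact open subgroupoids. The next proposition is a variant of the comparison with FDC in [GWY].

**Proposition 7.1.** *Suppose Γ ⋉ Z has finite decomposition complexity with respect to a set of open subgroupoids, each of which is relatively compact or proper. Then Γ has FDC.*

*Proof.* Use the metric |g′g⁻¹| on Γ. Inversion identifies it with the left-invariant metric. Fix z ∈ Z.

Let ℋ be an open subgroupoid and Q a compact subset of its unit space. Define an equivalence relation on {g : gz ∈ Q} by

$$g\sim g'\iff(g'g^{-1},gz)\in\mathcal H.$$

Let 𝒴(ℋ,Q) be the family of equivalence classes. Call ℋ *good* if this family has FDC for every Q. If ℋ is relatively compact or proper, the families are bounded, so ℋ is good.

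Suppose ℋ decomposes over good subgroupoids. Given Q and r, take Vᵢ and ℋᵢ as above. Write Q = Q₁ ∪ Q₂ with Qᵢ ⊂ Vᵢ compact. Each Y ∈ 𝒴(ℋ,Q) is the union of the two sets Yᵢ = {g ∈ Y : gz ∈ Qᵢ}.

The r-connected components of Yᵢ are r-disjoint, and each lies in a member of 𝒴(ℋᵢ,Qᵢ). FDC passes to families of subspaces and to unions of two families. So 𝒴(ℋ,Q) is (1,r)-decomposable over an FDC family for every r, and ℋ is good.

It follows that Γ ⋉ Z is good. Finally, 𝒴(Γ ⋉ Z, Z) = {Γ}. ∎

**Proof of Corollary B(3).** The Grigorchuk group is infinite, finitely generated, amenable and residually finite [dlH, Ch. VIII]. Its profinite completion is a Cantor set on which it acts freely and minimally, and the action groupoid is amenable. By Corollary B(1) and Proposition 7.1, this groupoid does not have finite dynamical complexity. ∎

The obstruction applies to every action of the Grigorchuk group on a nonempty compact Hausdorff space. The decompositions of [GWY] and [O] cannot reduce any of these amenable groupoids to proper ones.
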